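\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\range}{range}
\newcommand{\C}{\mathcal C}
\newcommand{\Lang}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}

\title[Equivariant extension and acyclicity]{Equivariant extension of partial automorphisms and acyclicity of automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
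We prove that the automorphism group of the random graph, taken as a discrete group, has trivial integral homology and trivial real bounded cohomology in all positive degrees. The same holds for every free homogeneous structure over a finite relational language, for Hall's universal group, and for the isometry groups of the Urysohn space and the Urysohn sphere. In particular, all central extensions of these groups split. We first extend partial automorphisms of finite structures so that the extensions commute with a given finite group. This produces a family of Polish groups with ample generics that is closed under taking centralisers of generic tuples. We then show that all groups in such a family are acyclic.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine the homology of the automorphism groups of several basic homogeneous structures. The results are Theorem~\ref{T:main}, Corollary~\ref{C:examples} and Theorem~\ref{T:urysohn} below. They rest on a form of the \emph{extension property for partial automorphisms} (EPPA) in which the extensions must commute with a prescribed finite group. This form resembles the coherent EPPA of Siniora and Solecki \cite{SS}, in which the extensions must respect composition. We obtain it by means of the Mackey range construction, which \cite{SS} brought into the subject.

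Homology and bounded cohomology are always those of the underlying discrete group.

\begin{definition}
A group $G$ is \emph{acyclic} if $H_n(G;\Z)=0$ for all $n\geq 1$. It is \emph{boundedly acyclic} if $H^n_b(G;\R)=0$ for all $n\geq 1$.
\end{definition}

De la Harpe and McDuff \cite{HM} proved acyclicity for the automorphism groups of a number of large structures, including infinite sets, Hilbert space and the Lebesgue measure space. It is natural to ask whether the random graph and the Urysohn space belong on this list. In degree one the answer is known: the automorphism group of the random graph and the isometry group of the Urysohn sphere are simple \cite{Truss,TZ}, and a Polish group with a comeagre conjugacy class is perfect. We know of no earlier computation in higher degrees for these groups. As far as we are aware, it was not even known whether the automorphism group of the random graph has a non-split central extension.

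The usual method, which goes back to Mather \cite{Mather}, does not apply to them. In Berrick's formulation \cite{Berrick}, a group $G$ is \emph{binate} if for every finitely generated $H\leq G$ there are a homomorphism $\psi\colon H\to G$ and $u\in G$ with $h\psi(h)=u^{-1}\psi(h)u$ for all $h\in H$. Binate groups are acyclic \cite{Berrick} and boundedly acyclic \cite{FLM}. The defining equation forces $\psi(H)$ to commute with $H$, so it has no solution when $H\neq 1$ has trivial centraliser. The automorphism group of the random graph and the isometry group of the Urysohn space have trivial centres and dense two-generated subgroups \cite{Macpherson,Solecki}. Hence they are not binate.

We now fix terminology. Let $\Lang$ be a countable language whose relation symbols have positive arity. By a \emph{Fra\"iss\'e class} we mean a class of finite $\Lang$-structures that is closed under isomorphisms and substructures, has countably many isomorphism types, and has the joint embedding and amalgamation properties. We allow the empty structure when $\Lang$ has no constants. Thus each structure has a least substructure, and amalgamation includes amalgamation over it. A \emph{partial automorphism} of $A$ is an isomorphism between substructures of $A$. A class has \emph{EPPA} if each member $A$ is a substructure of a member $B$ such that all partial automorphisms of $A$ extend to automorphisms of $B$.

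For a group $\Gamma$, a \emph{$\Gamma$-structure} is an $\Lang$-structure with an action of $\Gamma$ by automorphisms. We regard the elements of $\Gamma$ as unary function symbols. So substructures of a $\Gamma$-structure are $\Gamma$-invariant, and its embeddings, automorphisms and partial automorphisms are $\Gamma$-equivariant. Given a class $\C$, let $\C^\Gamma$ consist of all $\Gamma$-structures whose underlying $\Lang$-structure is in $\C$.

\begin{definition}
A Fra\"iss\'e class $\C$ has \emph{equivariant amalgamation} if $\C^\Gamma$ has the amalgamation property for every finite group $\Gamma$. It has \emph{equivariant EPPA} if $\C^\Gamma$ has EPPA for every finite group $\Gamma$.
\end{definition}

\begin{theorem}\label{T:main}
Let $M$ be the limit of a Fra\"iss\'e class with equivariant amalgamation and equivariant EPPA. Then $\Aut(M)$ is acyclic and boundedly acyclic.
\end{theorem}

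We verify the hypotheses for three kinds of classes. A \emph{free amalgamation class} is a Fra\"iss\'e class in a relational language that is closed under free amalgams, and its limit is a \emph{free homogeneous structure}. By a \emph{distance set} we mean a set $S=\Lambda\cap[0,r]$, where $\Lambda$ is a non-zero countable subgroup of $\R$ and $r$ is either a positive element of $\Lambda$ or $\infty$. The finite metric spaces with distances in $S$ form a Fra\"iss\'e class, whose limit we denote by $\U_S$.

\begin{theorem}\label{T:classes}
The following have equivariant amalgamation and equivariant EPPA:
\begin{enumerate}[label=(\roman*),noitemsep]
\item every free amalgamation class over a finite relational language;
\item the class of finite metric spaces with distances in a given distance set;
\item the class of finite groups.
\end{enumerate}
\end{theorem}

The two theorems together give the following.

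\begin{corollary}\label{C:examples}
Let $M$ be a free homogeneous structure over a finite relational language, or one of the spaces $\U_S$, or Hall's universal locally finite group. Then $\Aut(M)$ is acyclic and boundedly acyclic.
\end{corollary}

This covers the random graph, the random hypergraphs, the generic $K_n$-free graphs, Henson's directed graphs and the rational Urysohn space. Since every countable distance set is allowed, we can also pass to the complete spaces.

\begin{theorem}\label{T:urysohn}
The isometry groups of the Urysohn space and of the Urysohn sphere are acyclic and boundedly acyclic.
\end{theorem}

By the universal coefficient theorem, all these groups have trivial cohomology in positive degrees with any trivial coefficients. In particular, their central extensions split, with no continuity assumption.

Theorem~\ref{T:main} follows from two more precise results. Recall that a Polish group $G$ has \emph{ample generics} if, for each $k\geq 1$, diagonal conjugation has a comeagre orbit in $G^k$. Tuples in that orbit are called \emph{generic}. We write $F_k$ for the free group of rank $k$, and we give automorphism groups of countable structures the topology of pointwise convergence.

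\begin{theorem}\label{T:generic}
Let $\C$ be a Fra\"iss\'e class with equivariant amalgamation and equivariant EPPA, and let $\Gamma$ be a finitely generated group. Then $\C^\Gamma$ is a Fra\"iss\'e class. If $M_\Gamma$ is its limit and $G_\Gamma=\Aut(M_\Gamma)$, then
\begin{enumerate}[label=(\roman*),noitemsep]
\item $G_\Gamma$ has ample generics;
\item the centraliser in $G_\Gamma$ of a generic $k$-tuple is isomorphic to $G_{\Gamma\times F_k}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:step}
Let $G$ be a Polish group with ample generics. Put $C_0=G$ and, for $k\geq 1$, let $C_k$ be the centraliser of a generic $k$-tuple. Let $n\geq 1$.
\begin{enumerate}[label=(\roman*),noitemsep]
\item If $H_q(C_k;\Z)=0$ for all $k\geq 0$ and $0<q<n$, then $H_n(G;\Z)=0$.
\item If $H_b^q(C_k;\R)=0$ for all $k\geq 0$ and $0<q<n$, then $H_b^n(G;\R)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
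We show by induction on $n\geq 1$ that $H_n(G_\Gamma;\Z)=0$ and $H^n_b(G_\Gamma;\R)=0$ for all finitely generated $\Gamma$ at once. Assume this in all positive degrees below $n$, and fix $\Gamma$. By Theorem~\ref{T:generic}, the group $G_\Gamma$ has ample generics, and its subgroups $C_k$ are isomorphic to the groups $G_{\Gamma\times F_k}$. The inductive hypothesis applies to these, so Theorem~\ref{T:step} gives the assertion in degree $n$. For trivial $\Gamma$ we have $G_\Gamma=\Aut(M)$.
\end{proof}

Since $H^1_b(\,\cdot\,;\R)$ vanishes for every group, Theorem~\ref{T:step}(ii) also has an unconditional consequence.

\begin{corollary}
Every Polish group $G$ with ample generics satisfies $H^2_b(G;\R)=0$.
\end{corollary}

Several ingredients come from earlier work. The passage from EPPA and amalgamation to ample generics is due to Hodges, Hodkinson, Lascar and Shelah \cite{HHLS}, and was developed by Kechris and Rosendal \cite{KR}. For trivial $\Gamma$, Theorem~\ref{T:generic}(i) was known in our examples \cite{SS,Solecki,KR,Song}. Equivariant EPPA for free amalgamation classes is a special case of the theorem of Evans, Hubi\v cka and Ne\v set\v ril on unary functions \cite{EHN}; we give a short direct proof. Complexes of tuples in general position are a standard tool in homological stability, and Monod and Nariman \cite{MN} used them, with ultralimits, to compute bounded cohomology. What appears to be new is the use of the two-sided action of $G\times G$ on generic tuples of $G$, together with the induction through centralisers.

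Section~\ref{S:ext} contains the proof of Theorem~\ref{T:classes}. Theorems~\ref{T:generic} and~\ref{T:step} are proved in Sections~\ref{S:gen} and~\ref{S:hom}, which are independent of each other. Section~\ref{S:ury} deduces Theorem~\ref{T:urysohn}.

\section{Strengthening of the Extension Theorems in the Presence of a Group Action}\label{S:ext}

In this section $\Gamma$ is a finite group.

\subsection{A Mackey range with two commuting actions}

In \cite[Lemma 2.2]{SS}, following Mackey \cite{Mackey}, an extension of $A$ is built as a quotient of the product of $A$ with a finite group $G$, and $G$ acts through its own coordinate. This leaves the other coordinate free to carry an action of $\Gamma$, which then commutes with that of $G$.

Let $A$ be a finite $\Gamma$-set, let $C\supseteq A$ be a finite set, and let $G$ be a group of permutations of $C$. We do not assume that $\Gamma$ acts on $C$. Define an equivalence relation on $G\times A$ by
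\[
(g,a)\sim(h,b)\iff g(\gamma a)=h(\gamma b)\ \text{ for all }\gamma\in\Gamma .
\]
Let $B=(G\times A)/{\sim}$, and write $[g,a]$ for the class of $(g,a)$. Put
\[
h\cdot[g,a]=[hg,a],\qquad \gamma\cdot[g,a]=[g,\gamma a],\qquad
\iota(a)=[1,a],\qquad \pi([g,a])=g(a).
\]

\begin{lemma}\label{L:mackey}
These formulas define commuting actions of $G$ and $\Gamma$ on $B$, a $\Gamma$-equivariant injection $\iota\colon A\to B$, and a $G$-equivariant map $\pi\colon B\to C$. Moreover:
\begin{enumerate}[label=(\roman*),noitemsep]
\item if $\pi(\gamma y)=\pi(\gamma z)$ for all $\gamma\in\Gamma$, then $y=z$;
\item if $p$ is an equivariant bijection between $\Gamma$-invariant subsets of $A$ and $g\in G$ extends $p$, then $g\cdot\iota(a)=\iota(p(a))$ for all $a\in\dom(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The relation $\sim$ is preserved by multiplying first coordinates on the left by an element of $G$. It is also preserved by applying an element of $\Gamma$ to second coordinates. So both actions are well defined, and they commute because they act on different coordinates. Taking $\gamma=1$ in the definition of $\sim$ shows that $\pi$ is well defined. We have $\pi\iota(a)=a$, so $\iota$ is injective. Equivariance of $\iota$ and $\pi$ is clear, and (i) restates the definition of $\sim$. For (ii), note that $g(\gamma a)=p(\gamma a)=\gamma p(a)$ for all $\gamma$, so $[g,a]=[1,p(a)]$.
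\end{proof}

We call the sets $g\cdot\iota(A)$, for $g\in G$, the \emph{charts} of $B$. They cover $B$.

\subsection{Free amalgamation classes}

Let $\Lang$ be finite and relational. A structure is a \emph{Gaifman clique} if any two distinct points of it occur together in a tuple satisfying some relation. We use two known results. The first is the Hodkinson--Otto theorem \cite{HO}; see \cite[Theorem 1.12]{SS} for its coherent form. The second is \cite[Lemma 4.5]{SS}.

\begin{fact}\label{F:HO}
Every finite structure $A$ in a finite relational language is a substructure of a finite structure $C$ with the following properties. Each partial automorphism of $A$ extends to an automorphism of $C$, and each Gaifman clique in $C$ is mapped into $A$ by some automorphism of $C$.
\end{fact}

\begin{fact}\label{F:cliques}
For every free amalgamation class $\C$ there is a family $\mathcal F$ of Gaifman cliques such that a finite structure is in $\C$ exactly when no member of $\mathcal F$ embeds in it.
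\end{fact}

\begin{proof}[Proof of Theorem~\ref{T:classes}(i)]
Let $\C$ be a free amalgamation class. If $B_1,B_2\in\C^\Gamma$ have a common substructure $A$, then the union of the two actions is an action by automorphisms on the free amalgam of $B_1$ and $B_2$ over $A$. This gives equivariant amalgamation.

Now let $A\in\C^\Gamma$. Expand the underlying $\Lang$-structure to a relational structure $A^+$ by binary relations
\[
E=A\times A\qquad\text{and}\qquad E_\gamma=\{(a,\gamma a)\mid a\in A\}\quad(\gamma\in\Gamma).
\]
Each partial automorphism of the $\Gamma$-structure $A$ is a partial automorphism of $A^+$. Apply Fact~\ref{F:HO} to $A^+$ to obtain $C$, let $G=\Aut(C)$, and form $B$ as above. For an $m$-ary $R\in\Lang$ let
\[
R^B=\big\{([g,a_1],\dots,[g,a_m])\ \big|\ g\in G,\ (a_1,\dots,a_m)\in R^A\big\}.
\]
Both $G$ and $\Gamma$ preserve $R^B$, and $\pi$ maps $R^B$ into $R^C$.

The map $\iota$ is an embedding. Indeed, it preserves each $R$ by definition. If $\iota(\bar a)\in R^B$, then $\bar a=\pi\iota(\bar a)\in R^C$, so $\bar a\in R^A$. It follows that every chart is a copy of $A$. By Lemma~\ref{L:mackey}(ii), each partial automorphism of the $\Gamma$-structure $\iota(A)$ extends to an automorphism of the $\Gamma$-structure $B$.

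It remains to show that $B\in\C$. By Fact~\ref{F:cliques}, it suffices to prove that every Gaifman clique $Q\subseteq B$ lies in a chart. Put
\[
Q^*=\{\pi(\gamma y)\mid y\in Q,\ \gamma\in\Gamma\}\subseteq C .
\]
Any two points $y,z\in Q$, equal or not, lie in a common chart $g\cdot\iota(A)$. All the points $\pi(\gamma y)$ and $\pi(\gamma z)$ then lie in $g(A)$, so any two of them are $E$-related. Thus $Q^*$ is a Gaifman clique in $C$, and there is $h\in G$ with $h^{-1}(Q^*)\subseteq A$.

Let $y=[g,a]\in Q$ and put $b=h^{-1}g(a)\in A$. For each $\gamma\in\Gamma$ we have $E_\gamma(a,\gamma a)$ in $C$, and hence $E_\gamma\big(b,h^{-1}g(\gamma a)\big)$. Both entries of the last pair are in $A$, so $h^{-1}g(\gamma a)=\gamma b$. This says that $y=[h,b]$. Therefore $Q\subseteq h\cdot\iota(A)$.
\end{proof}

\subsection{Metric spaces}

Here we use Solecki's theorem \cite[Theorem 2.1]{Solecki}, in the form given in \cite[Corollary 1.13]{SS}.

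\begin{fact}\label{F:metric}
Every finite metric space $A$ is a subspace of a finite metric space $C$ such that each partial isometry of $A$ extends to an isometry of $C$, and all distances in $C$ are sums of distances in $A$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{T:classes}(ii)]
Let $S=\Lambda\cap[0,r]$ be a distance set. Suppose that $B_1,B_2$ are finite $S$-valued spaces with isometric $\Gamma$-actions that agree on $A=B_1\cap B_2$. If $A\neq\emptyset$, put
\[
d(x,y)=\min\Big\{r,\ \min_{a\in A}\big(d(x,a)+d(a,y)\big)\Big\}
\qquad(x\in B_1\setminus A,\ y\in B_2\setminus A).
\]
If $A=\emptyset$, let all these distances equal one positive element of $S$ that bounds both diameters. In each case we get an $S$-valued metric on $B_1\cup B_2$ which is invariant under $\Gamma$. This gives equivariant amalgamation.

Now let $A$ be a finite $S$-valued space with an isometric $\Gamma$-action. Take $C$ from Fact~\ref{F:metric} and truncate its metric at $r$. The resulting metric $d_C$ is $S$-valued, agrees with the metric of $A$, and is preserved by all isometries of the original metric. Let $G$ be the isometry group of $d_C$, form $B$, and put
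\[
d_B(y,z)=\max_{\gamma\in\Gamma}d_C\big(\pi(\gamma y),\pi(\gamma z)\big).
\]
This is an $S$-valued metric by Lemma~\ref{L:mackey}(i), and both $G$ and $\Gamma$ preserve it. The map $\iota$ is isometric, since $\pi(\gamma\cdot\iota(a))=\gamma a$ and $\Gamma$ acts on $A$ by isometries. Lemma~\ref{L:mackey}(ii) finishes the proof.
\end{proof}

In both proofs the extension of a partial automorphism to $B$ is the image of its extension to $C$ under a homomorphism $G\to\Aut(B)$. Starting from the coherent theorems of \cite{SS}, we therefore get coherent EPPA for these classes $\C^\Gamma$. The later sections need only EPPA.

\subsection{Finite groups}

We use the fact that fundamental groups of finite graphs of finite groups are virtually free, hence residually finite, and contain their vertex groups \cite[II.2.6]{Serre}.

\begin{proof}[Proof of Theorem~\ref{T:classes}(iii)]
For amalgamation, let $B_1,B_2$ be finite groups with $\Gamma$-actions and a common substructure $A$, and put
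\[
P=(B_1\rtimes\Gamma)*_{A\rtimes\Gamma}(B_2\rtimes\Gamma).
\]
For EPPA, let $A$ be a finite group with a $\Gamma$-action. Let $P$ be the HNN extension of $A\rtimes\Gamma$ that has, for each equivariant partial automorphism $p$, a stable letter $t_p$ with
\[
t_p\,a\,t_p^{-1}=p(a)\quad(a\in\dom(p)),\qquad t_p\,\gamma\,t_p^{-1}=\gamma\quad(\gamma\in\Gamma).
\]
Equivariance of $p$ ensures that these formulas define an isomorphism from $\dom(p)\rtimes\Gamma$ to $\range(p)\rtimes\Gamma$.

In both cases there is a retraction $\rho\colon P\to\Gamma$ that kills the given groups $B_1,B_2$ or $A$, and all stable letters. Choose a normal subgroup $N$ of finite index in $P$ that lies in $\ker\rho$ and meets the vertex groups trivially. Let $\Gamma$ act on the finite group $B=\ker\rho/N$ by conjugation. In the first case $B$ is the required amalgam. In the second case $A$ embeds equivariantly in $B$, and conjugation by $t_p$ is an automorphism of $B$ that extends $p$ and commutes with $\Gamma$.
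\end{proof}

\section{Generic Tuples and Their Centralisers}\label{S:gen}

In this section we prove Theorem~\ref{T:generic}. Let $\C$ have equivariant amalgamation and equivariant EPPA, and let $\Gamma$ be finitely generated.

The actions of $\Gamma$ on finitely many finite structures factor through a common finite quotient. So $\C^\Gamma$ has amalgamation and EPPA. The least substructures of members of $\C$ are all isomorphic, and automorphisms fix them pointwise. Hence amalgamation in $\C^\Gamma$ implies joint embedding. Since $\Gamma$ is finitely generated, $\C^\Gamma$ has countably many isomorphism types. Thus it is a Fra\"iss\'e class.

We recall how its limit is recognised. A countable $\Gamma$-structure $N$ is isomorphic to $M_\Gamma$ if and only if
\begin{enumerate}[label=(\alph*),noitemsep]
\item each finite subset of $N$ lies in a finite substructure belonging to $\C^\Gamma$; and
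\item whenever $A\subseteq N$ is a finite substructure and $A\subseteq B\in\C^\Gamma$, there is an embedding $B\to N$ that is the identity on $A$.
\end{enumerate}

Fix $k\geq 1$ and put $\Gamma'=\Gamma\times F_k$. A $\Gamma'$-structure is the same thing as a $\Gamma$-structure together with a $k$-tuple of its automorphisms. By a \emph{condition} we mean a pair $(A,\bar\alpha)$, where $A$ is a finite substructure of $M_\Gamma$ and $\bar\alpha$ is a $k$-tuple of automorphisms of the $\Gamma$-structure $A$. Each condition is a member of $\C^{\Gamma'}$, and there are countably many conditions. Let $[A,\bar\alpha]$ be the set of tuples in $G_\Gamma^k$ that extend $\bar\alpha$. This set is open, and it is non-empty by homogeneity of $M_\Gamma$.

\begin{lemma}\label{L:dense}
Let $U\subseteq G_\Gamma^k$ be non-empty and open, and let $T\subseteq M_\Gamma$ be finite. There is a condition $(A,\bar\alpha)$ with $T\subseteq A$ and $[A,\bar\alpha]\subseteq U$.
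\end{lemma}

\begin{proof}
Take $\bar g\in U$. Choose a finite substructure $A_0\supseteq T$ of $M_\Gamma$ such that every tuple agreeing with $\bar g$ on $A_0$ is in $U$. Let $A_1$ be a finite substructure containing $A_0$ and all $g_i(A_0)$. The restrictions of the $g_i$ to $A_0$ are partial automorphisms of $A_1$. By EPPA in $\C^\Gamma$, they extend to automorphisms $\alpha_i$ of some $A\in\C^\Gamma$ containing $A_1$. By (b) for $M_\Gamma$, we may take $A_1\subseteq A\subseteq M_\Gamma$.
\end{proof}

\begin{lemma}\label{L:comeagre}
For comeagre many $\bar g\in G_\Gamma^k$, the $\Gamma'$-structure $(M_\Gamma,\bar g)$ is isomorphic to $M_{\Gamma'}$.
\end{lemma}

\begin{proof}
We check (a) and (b) for $\Gamma'$. For each finite $T\subseteq M_\Gamma$, the union of the sets $[A,\bar\alpha]$ with $T\subseteq A$ is open, and it is dense by Lemma~\ref{L:dense}. So (a) holds for comeagre many $\bar g$.

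For (b), fix a condition $(A,\bar\alpha)$ and an extension $B\in\C^{\Gamma'}$ of it. There are countably many such choices, up to isomorphism over $A$. Let $W$ be the set of $\bar g$ such that either $\bar g\notin[A,\bar\alpha]$, or $B$ embeds in $(M_\Gamma,\bar g)$ over $A$. It suffices to find, inside each non-empty open $U$, a non-empty open subset of $W$.

By Lemma~\ref{L:dense}, there is a condition $(A',\bar\alpha')$ with $A\subseteq A'$ and $[A',\bar\alpha']\subseteq U$. If $\bar\alpha'$ does not extend $\bar\alpha$, then $[A',\bar\alpha']\subseteq W$. Otherwise, amalgamate $(A',\bar\alpha')$ and $B$ over $(A,\bar\alpha)$ in $\C^{\Gamma'}$. By (b) for $M_\Gamma$, the amalgam embeds in $M_\Gamma$ over $A'$ as a $\Gamma$-structure. Transporting the action of $F_k$ along this embedding gives a condition $(A'',\bar\alpha'')$ with $[A'',\bar\alpha'']\subseteq U\cap W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:generic}]
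An isomorphism from $(M_\Gamma,\bar g)$ to $(M_\Gamma,\bar h)$ is precisely an element of $G_\Gamma$ that conjugates $\bar g$ to $\bar h$. So the tuples $\bar g$ with $(M_\Gamma,\bar g)\cong M_{\Gamma'}$ form a single orbit, which is comeagre by Lemma~\ref{L:comeagre}. The centraliser of such a tuple is $\Aut(M_\Gamma,\bar g)\cong G_{\Gamma'}$.
\end{proof}

\section{Ample Generics and Homology}\label{S:hom}

In this section we prove Theorem~\ref{T:step}. Fix a Polish group $G$ with ample generics, and put $K=G\times G$. Let $D\leq K$ be the diagonal subgroup, and let $\pi_1,\pi_2\colon K\to G$ be the projections. Define $j\colon G\to K$ by $j(g)=(g,1)$. Then
\begin{equation}\label{E:proj}
\pi_1|_D=\pi_2|_D,\qquad \pi_1 j=\mathrm{id}_G,\qquad \pi_2 j\text{ is trivial}.
\end{equation}
We will show that $D$ accounts for all the homology of $K$ in degree $n$. By \eqref{E:proj}, this can happen only if $G$ has no homology in that degree.

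\subsection{The complex of generic tuples}

The group $K$ acts on $G^{k+1}$ by homeomorphisms:
\[
(a,b)\cdot(g_0,\dots,g_k)=(ag_0b^{-1},\dots,ag_kb^{-1}).
\]
Put $X_0=G$ and, for $k\geq 1$,
\[
X_k=\big\{(g_0,\dots,g_k)\ \big|\ (g_0^{-1}g_1,\dots,g_0^{-1}g_k)\text{ is generic}\big\}.
\]
For $0\leq i\leq k$, let $\partial_i$ delete the coordinate with index $i$. These maps are $K$-equivariant.

\begin{lemma}\label{L:complex}
\begin{enumerate}[label=(\roman*),noitemsep]
\item $X_k$ is a comeagre $K$-orbit in $G^{k+1}$, with point stabilisers isomorphic to $C_k$. The stabiliser of $1\in X_0$ is $D$.
\item $\partial_i(X_k)\subseteq X_{k-1}$ for $k\geq 1$ and $0\leq i\leq k$.
\item For each $x\in X_k$, the set $\{g\in G\mid (g,x)\in X_{k+1}\}$ is comeagre.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider the homeomorphism
\[
(g_0,\dots,g_k)\mapsto(g_0,\,g_0^{-1}g_1,\dots,g_0^{-1}g_k)
\]
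of $G^{k+1}$. It carries $X_k$ onto the product of $G$ with the comeagre orbit in $G^k$. In the new coordinates, $(a,b)$ sends $g_0$ to $ag_0b^{-1}$ and conjugates the other entries by $b$. So $X_k$ is comeagre, and it is a single orbit. The pair $(a,b)$ fixes $(1,h_1,\dots,h_k)$ exactly when $a=b$ and $b$ commutes with every $h_i$.

(ii) The map $\partial_i\colon G^{k+1}\to G^k$ is continuous and open, so $\partial_i^{-1}(X_{k-1})$ is comeagre. Hence it meets $X_k$. It is also $K$-invariant, so it contains the orbit $X_k$.

(iii) Apply the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Kechris} to $X_{k+1}$. It shows that the assertion holds for comeagre many $x\in G^{k+1}$, hence for some $x\in X_k$. Replacing $x$ by $(a,b)\cdot x$ replaces the set in question by its image under $g\mapsto agb^{-1}$. So the assertion holds on the whole orbit $X_k$.
\end{proof}

By (ii), the permutation modules $\Z[X_k]$ form a chain complex with differential $\partial=\sum_i(-1)^i\partial_i$. We augment it by letting $X_{-1}$ consist of the empty tuple, so that $\Z[X_{-1}]=\Z$.

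\begin{lemma}\label{L:exact}
\begin{enumerate}[label=(\roman*),noitemsep]
\item The complex $\cdots\to\Z[X_1]\to\Z[X_0]\to\Z\to 0$ is exact.
\item For every set $Y$, the complex
\[
0\to\ell^\infty(Y)\to\ell^\infty(Y\times X_0)\to\ell^\infty(Y\times X_1)\to\cdots,
\]
with differential $\delta=\sum_i(-1)^i\partial_i^*$, is exact.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $z=\sum_x n_x x$ be a cycle in $\Z[X_k]$. By Lemma~\ref{L:complex}(iii), there is $g\in G$ such that $(g,x)\in X_{k+1}$ for all of the finitely many $x$ with $n_x\neq 0$. We have
\[
\partial(g,x)=x-\sum_i(-1)^i(g,\partial_i x).
\]
Since $\partial z=0$, it follows that $z=\partial\sum_x n_x(g,x)$.

(ii) Fix an ultrafilter $\mathcal U$ on $G$ that contains all comeagre sets. For $f\in\ell^\infty(Y\times X_{k+1})$ define
\[
(sf)(y,x)=\lim_{g\to\mathcal U}f\big(y,(g,x)\big)\qquad(y\in Y,\ x\in X_k).
\]
This makes sense by Lemma~\ref{L:complex}(iii), and $\|sf\|_\infty\leq\|f\|_\infty$. The formula for $\partial(g,x)$ gives $s\delta+\delta s=\mathrm{id}$.
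\end{proof}

\subsection{Vanishing of homology}

\begin{proof}[Proof of Theorem~\ref{T:step}(i)]
By Lemma~\ref{L:exact}(i), the modules $\Z[X_k]$ form a resolution of the trivial $K$-module $\Z$. So there is a first quadrant spectral sequence \cite[VII.5]{Brown}
\[
E^1_{k,q}=H_q(K;\Z[X_k])\ \Longrightarrow\ H_{k+q}(K;\Z).
\]
By Shapiro's lemma and Lemma~\ref{L:complex}(i), we have $E^1_{k,q}\cong H_q(C_k;\Z)$. The edge map $E^1_{0,n}\to H_n(K;\Z)$ is the map induced by the inclusion $D\leq K$.

Consider the terms with $k+q=n$ and $k>0$. Those with $q>0$ vanish by assumption. In the row $q=0$ every term is $\Z$, and every face map induces the identity, because each $X_k$ is a single orbit. So the differential $E^1_{k,0}\to E^1_{k-1,0}$ is multiplication by $\sum_{i=0}^k(-1)^i$. This number is $0$ for odd $k$ and $1$ for even $k$. Hence $E^2_{k,0}=0$ for all $k>0$.

It follows that the edge map $H_n(D;\Z)\to H_n(K;\Z)$ is surjective. By \eqref{E:proj}, the maps $(\pi_1)_*$ and $(\pi_2)_*$ then agree on $H_n(K;\Z)$. Composing with $j_*$, we see that the identity map of $H_n(G;\Z)$ is zero.
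\end{proof}

\subsection{Vanishing of bounded cohomology}

We use the standard fact that, for any subgroup $H\leq K$, the complex $\ell^\infty(K^{\bullet+1})^H$ with the homogeneous differential computes $H_b^\bullet(H;\R)$. The inclusion of the $K$-invariants into the $H$-invariants induces the restriction map. See \cite[Chapter 4]{Frigerio}.

\begin{proof}[Proof of Theorem~\ref{T:step}(ii)]
Consider the first quadrant double complex
\[
L^{k,q}=\ell^\infty(K^{q+1}\times X_k)^K .
\]
It carries the homogeneous differential in the variable $q$ and the differential $\delta$ in the variable $k$.

Fix $q$. Setting the first $K$-coordinate equal to $1$ identifies $L^{k,q}$ with $\ell^\infty(K^q\times X_k)$, compatibly with $\delta$. By Lemma~\ref{L:exact}(ii), the complex $L^{\bullet,q}$ is a resolution of $\ell^\infty(K^{q+1})^K$. Hence the total complex computes $H_b^\bullet(K;\R)$.

Now fix $k$. Evaluation at a point of $X_k$ with stabiliser $H$ identifies $L^{k,\bullet}$ with $\ell^\infty(K^{\bullet+1})^H$. We obtain a spectral sequence
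\[
E_1^{k,q}\cong H^q_b(C_k;\R)\ \Longrightarrow\ H_b^{k+q}(K;\R),
\]
whose edge map is the restriction $H^n_b(K;\R)\to H^n_b(D;\R)$.

As before, the row $q=0$ consists of copies of $\R$ with differentials alternately $0$ and the identity, so $E_2^{k,0}=0$ for $k>0$. The other terms with $k+q=n$ and $k>0$ vanish by assumption. Thus the restriction map is injective. By \eqref{E:proj}, the maps $\pi_1^*$ and $\pi_2^*$ agree on $H^n_b(G;\R)$. Composing with $j^*$, we see that the identity map of $H^n_b(G;\R)$ is zero.
\end{proof}

\section{The Isometry Group of the Urysohn Space}\label{S:ury}

Let $r\in\{1,\infty\}$. Let $\U$ be the Urysohn sphere if $r=1$, and the Urysohn space if $r=\infty$. Thus $\U$ is complete and separable, its distances are at most $r$, and it realises every one-point metric extension, with distances at most $r$, of each of its finite subspaces. We reduce Theorem~\ref{T:urysohn} to the countable spaces $\U_S$ by two lemmas.

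\begin{lemma}\label{L:countable}
Every countable subgroup $H$ of $\Iso(\U)$ is contained in a subgroup isomorphic to $\Iso(\U_S)$, for some distance set $S$.
\end{lemma}

\begin{proof}
We construct increasing sequences of countable sets $Y_i\subseteq\U$ and countable groups $\Lambda_i\leq\R$. Let $Y_0$ be dense. Given $Y_i$, let $\Lambda_i$ be generated by $1$ and the distances in $Y_i$. Choose a countable $Y_{i+1}$ that contains $h(Y_i)$ for all $h\in H$, and that realises every one-point extension of a finite subspace of $Y_i$ with distances in $\Lambda_i\cap[0,r]$.

Put $Y=\bigcup_iY_i$ and $S=\big(\bigcup_i\Lambda_i\big)\cap[0,r]$. The space $Y$ is countable and $S$-valued, and it realises all $S$-valued one-point extensions of its finite subspaces. So $Y$ is isometric to $\U_S$. Since $Y$ is dense and $\U$ is complete, each isometry of $Y$ onto itself extends uniquely to an isometry of $\U$. Therefore the setwise stabiliser of $Y$ in $\Iso(\U)$ is isomorphic to $\Iso(\U_S)$. It contains $H$ by construction.
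\end{proof}

The bounded part of the next lemma is a compactness argument of the kind used for directed unions in \cite{FLM}.

\begin{lemma}\label{L:local}
Suppose that every countable subset of a group $G$ lies in a subgroup that is acyclic and boundedly acyclic. Then $G$ is acyclic and boundedly acyclic.
\end{lemma}

\begin{proof}
A cycle of positive degree in the bar complex involves only finitely many elements of $G$. It is therefore a boundary in an acyclic subgroup, and hence in $G$.

Let $n\geq 1$ and let $f\colon G^n\to\R$ be a bounded inhomogeneous cocycle. For a finite $T\subseteq G$, let $m(T)$ be the infimum of $\|b\|_\infty$ over all $b\colon\langle T\rangle^{n-1}\to\R$ whose coboundary is the restriction of $f$ to $\langle T\rangle^n$.

We claim that the numbers $m(T)$ have a finite upper bound. If not, choose $T_i$ with $m(T_i)>i$. The union of the $T_i$ lies in a boundedly acyclic subgroup. On that subgroup $f$ is the coboundary of a single bounded function $b$, and then $m(T_i)\leq\|b\|_\infty$ for all $i$. This is a contradiction.

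Fix $m>\sup_Tm(T)$, and let
\[
Z_T=\big\{b\in[-m,m]^{G^{n-1}}\ \big|\ \text{the coboundary of }b\text{ equals }f\text{ on }\langle T\rangle^n\big\}.
\]
Each $Z_T$ is closed in the product topology. It is non-empty, since a function on $\langle T\rangle^{n-1}$ can be extended by zero. Also $Z_{T\cup T'}\subseteq Z_T\cap Z_{T'}$. By compactness, some $b$ lies in all the $Z_T$. Then $b$ is bounded and its coboundary is $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:urysohn}]
By Lemma~\ref{L:countable} and Corollary~\ref{C:examples}, the group $\Iso(\U)$ satisfies the hypothesis of Lemma~\ref{L:local}.
\end{proof}

Our induction requires ample generics for all iterated centralisers of generic tuples. We do not know whether this is necessary.

\medskip
\noindent\textbf{Question.} Is every Polish group with ample generics acyclic? Is it boundedly acyclic?

\end{document}
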